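\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb, enumerate}
\usepackage[bookmarks=false]{hyperref}

\title{Von Neumann equivalence superrigidity for $q$-Gaussian factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{note}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
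\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\, \bar{\otimes}\,}
\newcommand{\op}{{\rm op}}

\begin{document}

\begin{abstract}
Let $M=\Gamma_q(\sH)$ be the $q$-Gaussian factor in infinitely many variables, where $0<|q|<1$. We determine all ${\rm II}_1$ factors that are von Neumann equivalent to $M$. Up to stable isomorphism, they are exactly the fixed point algebras $(M\ovt C)^G$, where $G\subset\cO(\sH)$ is a compact group acting on a finite factor $C$ with finite covolume. We also show that $q$ is an invariant of von Neumann equivalence, that every self-equivalence of $M$ is a direct integral of Bogoliubov automorphisms, and that $M$ is not von Neumann equivalent to any group von Neumann algebra.
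\end{abstract}
\maketitle

\section{Introduction}

To a real Hilbert space $\sH$ and a parameter $q\in(-1,1)$, Bo\.zejko and Speicher \cite{BS91} attach the $q$-Gaussian algebra $\Gamma_q(\sH)$. It is a free group factor when $q=0$, and it is the tracial member of Hiai's family of $q$-Araki-Woods factors \cite{Hia03}. All of these factors share the strong solidity of free group factors \cite{Av11, DP23, DT25, Iso26}. In infinitely many variables they nevertheless depend on $q$. Building on \cite{BCKW23}, Caspers \cite{Cas23} proved that $\Gamma_q(\ell^2)$ is not a free group factor for $q\neq0$. Ding and Tan \cite{DT25} obtained the corresponding result for a large class of $q$-Araki-Woods factors by showing that they are not biexact. Recently, Ding and Yang \cite{DY26} proved that the factors $\Gamma_q(\ell^2)$ are pairwise non-isomorphic.

The two notions underlying \cite{DT25}, biexactness and proper proximality, come from group theory, where they are invariants of measure equivalence \cite{Sak09, IPR19}. The counterpart of measure equivalence for ${\rm II}_1$ factors is the von Neumann equivalence of Ishan, Peterson and Ruth \cite{IPR19}, studied further in \cite{BV22} and, under the name W$^*$-correlation, in \cite{DV25}. It is much coarser than virtual isomorphism: for instance, it identifies the factors of any two icc lattices in the same locally compact group. Drimbe and Vaes \cite{DV25} found the equivalence classes of amenable algebras and proved rigidity theorems for tensor products and graph products. The strongest results of measured group theory, beginning with Furman's theorem on higher rank lattices \cite{Fur99}, describe the entire equivalence class of a nonamenable group.

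This article proves a theorem of that kind for $M=\Gamma_q(\sH)$, where $q\neq0$ and $\dim\sH=\infty$. Theorem~\ref{thm: class} states that \emph{a ${\rm II}_1$ factor is von Neumann equivalent to $M$ if and only if it is stably isomorphic to $(M\ovt C)^G$, for a compact group $G\subset\cO(\sH)$ acting on a finite factor $C$ with finite covolume}. Here finite covolume means that $L^2(C\rtimes G)$ is a finite dimensional module over $C\ovt C^\op$. Apart from separability, nothing is assumed about the unknown factor.

The first step is Theorem~\ref{thm: q}: \emph{$M$ is von Neumann equivalent to $\Gamma_r(\sK)$ only if $r=q$ and $\dim\sK=\infty$, and every self-equivalence of $M$ is a direct integral of Bogoliubov automorphisms}. For separable $\sH$ this contains the main theorem of \cite{DY26}, and it also describes all automorphisms and all finite index bimodules of $M$. It follows that every factor in the class of $M$ has trivial fundamental group, and that the class contains no group von Neumann algebra. Together with \cite{DV25}, it classifies finite tensor products of the factors $\Gamma_q(\ell^2)$ up to von Neumann equivalence (Corollary~\ref{cor: consequences}). The sign of $q$ is delicate in this setting, since the class of $M$ does contain a factor generated by variables that are pairwise $(-q)$-commuting (Example~\ref{ex: twist}).

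The main technical result, Theorem~\ref{thm: embedding}, concerns embeddings of $M$ into $\Gamma_r(\sK)\ovt Q$, where $Q$ is an arbitrary ${\rm II}_1$ factor. We bound the degree of the images of the generators by combining the averaging operators of \cite{BCKW23, DY26} with the finite dimensional approximations of \cite{DP23, DT25}. As in \cite{DY26}, we then compare the commutation of distant generators on the two sides. This is done through a bound on the angle between two subspaces of the Fock space (Proposition~\ref{prop: crossing}), which is unaffected by $Q$. When the bound is attained, Popa's spectral gap and malleability arguments \cite{Pop06, Pop08} lead to a unitary that makes the embedding linear. To pass to an arbitrary factor we follow Furman's strategy of composing an equivalence with its inverse.

\section{Preliminaries and notations}

All Hilbert spaces are separable and all von Neumann algebras have separable predual. Inner products are conjugate linear in the first variable, and embeddings of tracial von Neumann algebras are unital and trace preserving. We fix a free ultrafilter $\cU$ on $\N$.

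\subsection{$q$-Gaussian factors}
We refer to \cite{BKS97} for the following facts. For a real Hilbert space $\sH$, let $\ell(\xi)$ and $\rho(\xi)$ be the left and right creation operators on the $q$-Fock space $\cF_q(\sH)$, and put $s(\xi)=\ell(\xi)+\ell(\xi)^*$. The vacuum $\Omega$ is a cyclic trace vector for $\Gamma_q(\sH)=\{s(\xi)\mid\xi\in\sH\}''$, which is a ${\rm II}_1$ factor if $\dim\sH\geq2$ \cite{Ric05}. The Wick word $W(\xi_1\ot\cdots\ot\xi_n)$ is the element of $\Gamma_q(\sH)$ sending $\Omega$ to $\xi_1\ot\cdots\ot\xi_n$, and we call the $\xi_i$ its letters.

A product of Wick words is a sum over the partial pairings of their letters that have no pair inside a single word \cite[Theorem 3.3]{EP03}. The term of a pairing is the Wick word of the unpaired letters, multiplied by the inner products of the pairs, by $q$ for each crossing of two pairs, and by $q$ each time a pair encloses an unpaired letter. We call this the product formula.

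Let $P_m$ be the projection onto tensors of degree $m$ and $N=\sum_m mP_m$. For a closed subspace $\sF\subset\sH$, the operator $N_\sF$ counts the letters in $\sF$. A contraction $u$ between real Hilbert spaces induces a trace preserving u.c.p.\ map $\Gamma(u)$, which acts by $u$ on each letter and is an embedding if $u$ is isometric. We write $T_t=\Gamma(t\id)$ and $\alpha_g=\Gamma(g)$ for $g\in\cO(\sH)$. The group $\cO(\sH)$ carries the strong topology.

The relation $[\ell(e)^*,\rho(f)]=\langle e,f\rangle q^N$ gives
$$s(e)Js(f)J=\ell(e)Js(f)J+Js(f)J\ell(e)^*+\langle e,f\rangle q^N.$$
If $(e_i)$ and $(f_i)$ are orthonormal sequences, then $\|\sum_i\ell(e_i)\ell(e_i)^*\|\leq(1-|q|)^{-1}$ \cite[Lemma 2.1]{Hia03}. With $c_q=4/(1-|q|)$, it follows that
\begin{gather}
\Big\|\frac1n\sum_{i=1}^n\big(s(e_i)Js(f_i)J-\langle e_i,f_i\rangle q^N\big)\Big\|\leq\frac{c_q}{\sqrt n},\label{eq: average}\\
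\Big\|\frac1n\sum_{i=1}^ns(e_i)\ot s(f_i)^\op\Big\|_{\min}\leq\frac{c_q}{\sqrt n}.\label{eq: min}
\end{gather}
Since $\ell(e_j)^*\to0$ strongly, we also have
\begin{equation}\label{eq: weak limit}
s(e_j)as(e_j)\to T_q(a)\quad\text{weakly, for all }a\in\Gamma_q(\sH).
\end{equation}

\subsection{Von Neumann equivalence}\label{sec: vne}
Let $A$, $B$ and $Q$ be tracial von Neumann algebras. An $A$-$B$ bimodule is \emph{coarse} if it is contained in a multiple of $L^2A\ot L^2B$. Its \emph{coarse dimension} is then its dimension over $A\ovt B^\op$. If $B\subset B_1$, then $\cH$ is coarse of dimension $d$ if and only if the $A$-$B_1$ bimodule $\cH\ot_BL^2B_1$ is.

A \emph{correlation} between $A$ and $B$ with coefficients in $Q$ is a nonzero $A$-$(B\ovt Q)$ bimodule that has finite dimension over $B\ovt Q$ and is coarse of finite dimension as an $A$-$Q$ bimodule. Its \emph{index} is the ratio of these two dimensions. Two ${\rm II}_1$ factors are \emph{von Neumann equivalent}, written $A\sim B$, if there is a correlation between them. The commutant of $Q$ is then a coupling in the sense of \cite[Definition 7.3]{IPR19}; see \cite{BV22, DV25} for the bimodule formulation.

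By induction to a larger algebra, $Q$ may always be taken to be a ${\rm II}_1$ factor. After cutting by a central projection of $B$, the correlation is then finitely generated over both $A\ovt Q^\op$ and $B\ovt Q$. The conjugate of such a correlation is a correlation with coefficients in $Q^\op$. The relative tensor product over $B$ of two of them, if nonzero, is a correlation whose coefficient algebra is the tensor product of the two coefficient algebras. For factors, the index is multiplicative.

An embedding $\theta:A\to B\ovt Q$ is called \emph{coarse} if $L^2(B\ovt Q)$ is a coarse $\theta(A)$-$Q$ bimodule. If $B$ and $Q$ are ${\rm II}_1$ factors, every correlation has the form $L^2B\ot\cK$ for a finite dimensional $Q$-module $\cK$. It is therefore given by a coarse embedding $A\to B\ovt Q^t$ of finite coarse dimension, where $Q^t$ is the commutant of $Q$ on $\cK$.

\section{Crossing estimates and Bogoliubov bimodules}

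This section contains the Fock space computations. The following notation is used for the rest of the paper.

\begin{note}\label{note 1}
Fix $q\in(-1,1)\setminus\{0\}$ and an infinite dimensional real Hilbert space $\sH$, and put $M=\Gamma_q(\sH)$. Given $r\in(-1,1)$ and a tracial von Neumann algebra $Q$, set $\cN(\sE)=\Gamma_r(\sE)\ovt Q$ for every real Hilbert space $\sE$. The maps $\Gamma(u)$, $P_m$ and $N_\sF$ act on the first tensor factor. We denote by $\E_\sF$ the expectation onto $\cN(\sF)$ and by $\E_Q$ the expectation onto $Q$. Note that $\E_\sF\E_{\sF'}=\E_{\sF\cap\sF'}$ if the projections onto $\sF$ and $\sF'$ commute.
\end{note}

\begin{prop}\label{prop: crossing}
Let $\sE=\sE_0\oplus\sE_1\oplus\sE_2$ and $A_i=\cN(\sE_0\oplus\sE_i)$ for $i=1,2$. If $\zeta$ and $\eta$ lie in the $\|\cdot\|_2$-closed linear spans of $A_1A_2$ and $A_2A_1$, respectively, then
$$|\langle\eta,\zeta\rangle|\leq\|\eta\|_2\,\big\||r|^{N_{\sE_1}N_{\sE_2}}\zeta\big\|_2,$$
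with the convention $0^0=1$.
\end{prop}
\begin{proof}
Let $a,a'$ range over the Wick words with $k$ letters in $\sE_1$ and all other letters in $\sE_0$. Let $b,b'$ range over those with $l$ letters in $\sE_2$ and all other letters in $\sE_0$. The products $ab$ and $b'a'$ satisfy $N_{\sE_1}=k$ and $N_{\sE_2}=l$. It therefore suffices to show that the cosine of the angle between the span of the $ab$ and the span of the $b'a'$ is at most $|r|^{kl}$. Such a bound is preserved by tensoring with $L^2Q$.

For $0<t<1$, modify the moment formula for $r$-Gaussian variables by giving weight $t$, instead of $r$, to each crossing between an $\sE_1$-pair and an $\sE_2$-pair. The resulting functional $\tau_t$ on noncommutative polynomials is the vacuum state of a mixed Gaussian system, so it is positive \cite{BS94}. The weights within $\sE_0\oplus\sE_i$ are unchanged. Hence $a,a',b,b'$, viewed as polynomials, are also Wick words of the mixed system, and their joint moments are sums over pairings with no pair inside a word.

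A pairing contributing to $\tau(b'^*a'^*ab)$ or $\tau(a'^*b'^*ba)$ has no crossing between an $\sE_1$-pair and an $\sE_2$-pair. Thus $\tau$ and $\tau_t$ define the same norm on each of the two spans. In a pairing contributing to $\tau(a'^*b'^*ab)$, each of the $k$ pairs in $\sE_1$ crosses each of the $l$ pairs in $\sE_2$. Thus
$$\tau(a'^*b'^*ab)=(r/t)^{kl}\tau_t(a'^*b'^*ab).$$
Now apply the Cauchy-Schwarz inequality for $\tau_t$ and let $t\to1$.
\end{proof}

The next estimate goes back to \cite{Av11}; see also \cite[Section 3]{DT25}. We include the argument because we need containment rather than weak containment.

\begin{lem}\label{lem: coarse}
Let $\sK_0\subset\sK$ have dimension $d<\infty$, and let $k\geq1$ satisfy $r^{2k}d<1$. The closed span in $\cF_r(\sK\oplus\sK)$ of the words with at least $k$ letters in $0\oplus\sK$ is a coarse $\Gamma_r(\sK_0\oplus0)$-bimodule.
\end{lem}
\begin{proof}
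This space is spanned by Wick words $b$ whose letters lie in $\sK_0$ or in $\sK_0^\perp$, with at least $k$ in $\sK_0^\perp$. Consider the operator $S_b(a)=\E_{\sK_0}(b^*ab)$ on $\cF_r(\sK_0)$. Expand left multiplication by $b^*$ and right multiplication by $b$ into normally ordered monomials. In a nonzero term, the letters in $\sK_0^\perp$ appear only in left annihilation operators and right creation operators. Move the annihilation operators to the right. Each $\ell(f)^*$ with $f\perp\sK_0$ vanishes on $\cF_r(\sK_0)$, so it has to be absorbed in a commutator, which produces a factor $r^N$. Hence $\|S_bP_m\|=O(|r|^{km})$ as $m\to\infty$, and $S_b$ is Hilbert-Schmidt. The functional $a\ot a'^\op\mapsto\langle b,aba'\rangle=\tau(S_b(a)a')$ is therefore normal on $\Gamma_r(\sK_0)\ovt\Gamma_r(\sK_0)^\op$.
\end{proof}

For $g\in\cO(\sH)$, let $\pi_g$ be the $M$-bimodule $L^2M$ with $a\cdot\xi\cdot b=\alpha_g(a)\xi b$. Let $\Pi$ be a projection valued measure on $\cO(\sH)$ acting on a Hilbert space $\cV=\int^\oplus\cV_g\,d\mu(g)$. We call
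$$\cV\ot L^2M=\int^\oplus\cV_g\ot\pi_g\,d\mu(g)$$
a \emph{Bogoliubov bimodule}, and we call $\cV=\cV\ot\Omega$ its \emph{vacuum space}. Its conjugate is a Bogoliubov bimodule with vacuum space $\overline\cV$. Note that $a\ot\zeta\mapsto a\zeta$ and $a\ot\zeta\mapsto\zeta a$ both define unitaries from $L^2M\ot\cV$ onto the bimodule. The vacuum space turns out to be canonical.

\begin{prop}\label{prop: bogoliubov}
The following statements hold.
\begin{enumerate}
\item Every bounded bimodular map $\cV\ot L^2M\to\cV'\ot L^2M$ between Bogoliubov bimodules has the form $S\ot1$, where $S$ intertwines $\Pi$ and $\Pi'$.
\item A nonzero Bogoliubov bimodule is not coarse.
\end{enumerate}
\end{prop}
\begin{proof}
Fix an orthonormal sequence $(e_i)$ in $\sH$ and put $b_{g,n}=\frac1n\sum_{i\leq n}s(e_i)\ot s(ge_i)^\op$. By (\ref{eq: average}),
\begin{equation}\label{eq: bgn}
\|\pi_h(b_{g,n})-t_n(h)q^N\|\leq c_q/\sqrt n,\quad\text{where }t_n(h)=\frac1n\sum_{i\leq n}\langle he_i,ge_i\rangle.
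\end{equation}
Taking $g$ in the support of $\Pi$ and comparing with (\ref{eq: min}) proves (2).

Each $\pi_g$ is irreducible, as $M$ is a factor. If a unitary $w$ intertwines $\pi_g$ and $\pi_h$, then (\ref{eq: bgn}) gives $wq^Nw^*=tq^N$ for some $t\in[-1,1]$. Comparing the tops of the spectra shows that $t=1$ and $w\Omega\in\C\Omega$. Since $w$ is right modular, it is a scalar, and so $g=h$.

Let $\mathfrak A$ be the separable ${\rm C}^*$-algebra generated by the left and right actions of the $s(\xi)$ in $\bigoplus_h\pi_h$. Fix $n$ with $c_q/\sqrt n<(1-|q|)/2$, and let $b_g\in\mathfrak A$ be the positive part of $b_{g,n}-(1+|q|)/2$. By (\ref{eq: bgn}), $\pi_h(b_g)$ has rank at most one for every $h$, and $\pi_g(b_g)\neq0$. Thus $b_g\mathfrak Ab_g$ is commutative, and the $b_g$ generate a liminal ideal $\mathfrak J$. The $\pi_g$ restrict to pairwise inequivalent irreducible representations of $\mathfrak J$, so $g\mapsto[\pi_g]$ is an injective Borel map into the standard Borel space $\widehat{\mathfrak J}$. By the multiplicity theory of type ${\rm I}$ ${\rm C}^*$-algebras \cite[Section 8.6]{Dix77}, the commutant of $\int^\oplus\cV_g\ot\pi_g\,d\mu(g)$ is $\int^\oplus\B(\cV_g)\ot1\,d\mu(g)$. Applying this to $\cV\oplus\cV'$ gives (1).
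\end{proof}

\section{Rigidity of coarse embeddings}

The goal of this section is the following theorem.

\begin{thm}\label{thm: embedding}
Let $r\in(-1,1)$, let $\sK$ be a real Hilbert space and $Q$ a ${\rm II}_1$ factor, and let $\theta:M\to\Gamma_r(\sK)\ovt Q$ be a coarse embedding. Then $\dim\sK=\infty$ and $|q|\leq|r|$.

If $|q|=|r|$, then $q=r$, and there are a unitary $v\in\Gamma_r(\sK)\ovt Q$, an abelian subalgebra $L^\infty(X)\subset Q$ and a measurable field of isometries $u_x:\sH\to\sK$ such that
$$v\theta(a)v^*=(\Gamma(u_x)(a))_{x\in X}\in\Gamma_r(\sK)\ovt L^\infty(X)\quad\text{for all }a\in M.$$
\end{thm}

\begin{note}\label{note 2}
Put $\cN=\cN(\sK)$. Fix an orthonormal basis $(e_i)$ of $\sH$, and set $x_i=s(e_i)$ and $y_i=\theta(x_i)$. Define $u_t:\sK\to\sK\oplus\sK$ by $u_t\xi=\cos(t)\xi\oplus\sin(t)\xi$, and identify $\sK$ with $u_0\sK$.
\end{note}

\subsection{Comparison of the parameters}

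\begin{lem}\label{lem: tight}
One has $\sup_j\|P_{>D}y_j\|_2\to0$ as $D\to\infty$. Moreover, $\|\E_{\sK_0}(y_j)\|_2\to0$ for every finite dimensional $\sK_0\subset\sK$. In particular, $\dim\sK=\infty$.
\end{lem}
\begin{proof}
Since $\theta$ is coarse, $L^2\cN\ot_QL^2\cN$ is a coarse $M$-bimodule. Fix $n$ and put $S=\frac1n\sum_{i\leq n}y_i\ot y_i^\op$. By (\ref{eq: min}), $S$ has norm at most $c_q/\sqrt n$ on this bimodule. By (\ref{eq: average}), $\|Sy_j-qy_j\|_2\leq c_q/\sqrt n$ in $L^2\cN$ for all $j$.

Choose a finite dimensional $\sK_0\subset\sK$ and $t\in(0,\pi/2)$ such that $y_i'=\E_{\sK_0}(y_i)$ satisfies $\|\Gamma(u_t)(y_i)-y_i'\|_2\leq n^{-1/2}$ for $i\leq n$. Define $S'$ from the $y_i'$ as above. Then
$$\|(S'-q)\Gamma(u_t)(y_j)\|_2=O(n^{-1/2}),$$
with a constant depending only on $q$. Take $k$ as in Lemma~\ref{lem: coarse}, and let $R$ be the projection onto $\{N_{0\oplus\sK}\geq k\}$. It commutes with $S'$, and its range is contained in a multiple of $L^2\cN(\sK_0)\ot_QL^2\cN(\sK_0)$. On the latter space $S'$ is a compression of $S$, so $\|S'R\|\leq c_q/\sqrt n$. Consequently, $\sup_j\|R\Gamma(u_t)(y_j)\|_2=O(n^{-1/2})$. On the other hand,
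$$\|R\Gamma(u_t)(y_j)\|_2^2=\sum_m\|P_my_j\|_2^2\sum_{l\geq k}\binom ml\sin^{2l}(t)\cos^{2m-2l}(t),$$
and the inner sum tends to $1$ as $m\to\infty$. Since $n$ is arbitrary, the first claim follows.

For $a\in\cN$, the number $\|\E_Q(ay_j)\|_2^2=\langle a^*\ot_Qa,\,y_j(1\ot_Q1)y_j\rangle$ tends to $0$, because $x_j\ot x_j^\op\to0$ weakly. Hence $\|P_{\leq D}\E_{\sK_0}(y_j)\|_2\to0$ for every $D$ and every finite dimensional $\sK_0$. The second claim now follows from the first.
\end{proof}

\begin{lem}\label{lem: windows}
After passing to a subsequence of $(y_j)$, there are finite dimensional subspaces $\sK_1\subset\sK_2\subset\cdots$ with dense union in $\sK$ such that $\|\E_{\sK_j}(y_j)\|_2\to0$ and, with $\sF_j=\sK_{j+1}\ominus\sK_j$,
\begin{equation}\label{eq: windows}
\lim_n\limsup_j\|y_j-\E_{\sK_n\oplus\sF_j}(y_j)\|_2=0.
\end{equation}
\end{lem}
\begin{proof}
Start with any exhaustion $(\sK_n)$ and put $\lambda_j(n,D)=\langle P_{\leq D}y_j,N_{\sK_n}P_{\leq D}y_j\rangle$. We may assume that $\lambda(n,D)=\lim_j\lambda_j(n,D)$ exists for all $n$ and $D$. It increases with $n$ to a limit $\lambda(D)\leq D$. Passing alternately to subsequences of $(y_j)$ and $(\sK_n)$, we arrange that
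$$\max_{D\leq j}|\lambda_j(j,D)-\lambda(j,D)|,\qquad\|\E_{\sK_j}(y_j)\|_2,\qquad\|y_j-\E_{\sK_{j+1}}(y_j)\|_2$$
are all less than $1/j$. On $L^2\cN(\sK_{j+1})$ one has $1-\E_{\sK_n\oplus\sF_j}\leq N_{\sK_j}-N_{\sK_n}$ for $n\leq j$. Hence
$$\limsup_j\|y_j-\E_{\sK_n\oplus\sF_j}(y_j)\|_2^2\leq\lambda(D)-\lambda(n,D)+\sup_j\|P_{>D}y_j\|_2^2.$$
Let $n\to\infty$ and then $D\to\infty$.
\end{proof}

From now on, indices that tend to infinity run through this subsequence. We next move the letters in $\sF_j$ out of $\sK$. Let $\sF_j'$ be a copy of $\sF_j$ and put $\sF'=\bigoplus_j\sF_j'$. Define
$$z_j\in\cN(\sK_j\oplus\sF_j')\subset\cN(\sK\oplus\sF')$$
to be the copy of $\E_{\sK_{j+1}}(y_j)-\E_{\sK_j}(y_j)\in\cN(\sK_j\oplus\sF_j)$. The $z_j$ are self-adjoint and uniformly bounded, and every word in $z_j$ has at least one letter in $\sF_j'$. By (\ref{eq: windows}), a fixed $a\in\cN$ and finitely many $y_j$ with large indices are approximated in $\cN(\sK_n\oplus\bigoplus_{j\geq n}\sF_j)$. The copies of these approximants in $\cN(\sK_n\oplus\bigoplus_{j\geq n}\sF_j')$ approximate $a$ and the $z_j$. Thus, for every noncommutative polynomial $p$,
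\begin{equation}\label{eq: moments}
\tau(p(a,z_{j_1},\dots,z_{j_m}))-\tau(p(a,y_{j_1},\dots,y_{j_m}))\to0\quad\text{as }\min_kj_k\to\infty.
\end{equation}
In particular, if $w$ is a product of $m$ of the $z_j$ with distinct indices tending to infinity, then
\begin{equation}\label{eq: isometric}
\E_\sK(w^*w)\to1\quad\text{and}\quad\E_\sK(ww^*)\to1\quad\text{weakly},
\end{equation}
since the corresponding elements of $M$ tend weakly to $1$.

\begin{lem}\label{lem: inequality}
One has $|q|\leq|r|$.
\end{lem}
\begin{proof}
For distinct $i,j\to\infty$, (\ref{eq: moments}) gives $\langle z_jz_i,z_iz_j\rangle\to q$ and $\|z_iz_j\|_2\to1$. Apply Proposition~\ref{prop: crossing} with $(\sE_0,\sE_1,\sE_2)=(\sK,\sF_i',\sF_j')$.
\end{proof}

\subsection{Construction of the unitary}
Assume for the rest of this section that $|q|=|r|$. For an isometry $u:\sK\to\sE$, put $z_j^u=\Gamma(u\oplus\id)(z_j)\in\cN(\sE\oplus\sF')$. For two isometries $u,u':\sK\to\sE$, set
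$$\cI(u,u')=\{w\in\cN(\sE)\mid\lim_{j\to\cU}\|z_j^uw-wz_j^{u'}\|_2=0\}.$$
Then $\cI(u,u')^*=\cI(u',u)$ and $\cI(u,u')\cI(u',u'')\subset\cI(u,u'')$. By (\ref{eq: isometric}), both $\|z_j^ua\|_2$ and $\|az_j^u\|_2$ tend to $\|a\|_2$ for $a\in\cN(\sE)$. We claim that
\begin{equation}\label{eq: locality}
\cI(u,u')\subset\cN(\sE_0),\quad\text{where }\sE_0=\overline{u\sK+u'\sK}.
\end{equation}
Indeed, if $w\in\cI(u,u')$, then applying $\E_{\sE_0\oplus\sF'}$ shows that $w'=w-\E_{\sE_0}(w)\in\cI(u,u')$. Proposition~\ref{prop: crossing} with $\sE_1=\sE\ominus\sE_0$ and $\sE_2=\sF'$ gives
$$\|w'\|_2^2=\lim_{j\to\cU}\langle z_j^uw',w'z_j^{u'}\rangle\leq|r|\|w'\|_2^2,$$
so $w'=0$.

\begin{lem}\label{lem: intertwiners}
The left supports of the elements of $\cI(u_0,u_{\pi/2})$ have supremum $1$.
\end{lem}
\begin{proof}
Let $\sE=\sK\oplus\sK$ and $0<t<\pi/2$. Put $\beta=\Gamma(u_t\oplus\id)$ and $d_j=\beta(z_j)-z_j$. By Lemma~\ref{lem: tight}, $\varepsilon=\sup_j\|d_j\|_2$ tends to $0$ with $t$, and we assume $\varepsilon<1/3$. Define $\Psi:\cN(\sE)\to\cN(\sE)$ as the weak limit
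$$\Psi(a)=\lim_{j\to\cU}\E_\sE(z_ja\beta(z_j)).$$
By (\ref{eq: isometric}), $\Psi$ is a corner of a u.c.p.\ map on $\M_2(\cN(\sE))$, and it is contractive for both $\|\cdot\|$ and $\|\cdot\|_2$. Expanding $\|z_ja-a\beta(z_j)\|_2^2$ shows that its fixed points lie in $\cI(u_0,u_t)$. We first prove that
\begin{equation}\label{eq: uniform}
\tau(\Psi^{m+1}(1))\geq1-\frac{6\varepsilon}{1-r^2}\quad\text{for all }m\geq0.
\end{equation}

Put $w=z_{j_m}\cdots z_{j_1}$, and let $\Lim$ denote $\lim_{j\to\cU}\lim_{j_1\to\cU}\cdots\lim_{j_m\to\cU}$. We may assume that the indices are distinct. By (\ref{eq: moments}),
$$\Lim\,\langle\beta(z_j)\beta(w),\beta(w)\beta(z_j)\rangle=q^m.$$
By (\ref{eq: isometric}), the limits of $\|\beta(w)d_j\|_2$ and $\|d_j\beta(w)\|_2$ are at most $\varepsilon$. The same limits with $z_j$ or $\beta(z_j)$ in place of $d_j$ equal $1$. Every word in $\beta(w)$ has at least $m$ letters in $\sF''=\bigoplus_k\sF_{j_k}'$, and every word in $d_j$, $z_j$ or $\beta(z_j)$ has a letter in $\sF_j'$. By Proposition~\ref{prop: crossing} for $(\sE,\sF'',\sF_j')$, replacing either occurrence of $\beta(z_j)$ by $z_j$ therefore changes the limit by at most $\varepsilon|r|^m$. Since $|q|=|r|$, we get
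$$\Lim\,|\langle z_j\beta(w),\beta(w)z_j\rangle|\geq(1-2\varepsilon)|r|^m.$$
Now apply Proposition~\ref{prop: crossing} to $(\sK\oplus0,\,(0\oplus\sK)\oplus\sF'',\,\sF_j')$. With $N'=N_{0\oplus\sK}$, it bounds the left side by $|r|^m\Lim\,\||r|^{N'}\beta(w)z_j\|_2$. Thus $\zeta=wz_j$ satisfies $\Lim\,\||r|^{N'}\beta(\zeta)\|_2\geq1-3\varepsilon$. The component of $\beta(\zeta)$ in $\{N'=0\}$ is $\cos(t)^{N_\sK}\zeta$, so
$$\||r|^{N'}\beta(\zeta)\|_2^2\leq r^2\|\zeta\|_2^2+(1-r^2)\|\cos(t)^{N_\sK}\zeta\|_2^2\leq r^2\|\zeta\|_2^2+(1-r^2)\langle\zeta,\beta(\zeta)\rangle.$$
Finally, $\Lim\,\|\zeta\|_2=1$ and $\Lim\,\langle\zeta,\beta(\zeta)\rangle=\tau(\Psi^{m+1}(1))$, because the spaces $\sF_j',\sF_{j_1}',\dots,\sF_{j_m}'$ are orthogonal. This proves (\ref{eq: uniform}).

Let $p(s,t)$ be the supremum of the left supports of $\cI(u_s,u_t)$. By (\ref{eq: uniform}) and the mean ergodic theorem, $\cI(u_0,u_t)$ contains a contraction of trace at least $1-6\varepsilon/(1-r^2)$. Hence $\tau(p(0,t))\to1$ as $t\to0$. By (\ref{eq: locality}) applied to $\cI(u_t,u_t)$, we have $p(t,0)\in\cN(u_t\sK)$. The reflection of $\sE$ in $u_t\sK$ exchanges $u_0$ and $u_{2t}$, so $p(t,0)=p(t,2t)$. The right supports of $\cI(u_0,u_t)$ lie under this projection. The left supports of $\cI(u_0,u_t)\cI(u_t,u_{2t})$ therefore have supremum $p(0,t)$, and $p(0,2t)\geq p(0,t)$. Starting from $t=2^{-n}\pi$ and letting $n\to\infty$, we obtain $p(0,\pi/2)=1$.
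\end{proof}

\begin{lem}\label{lem: unitary}
There is a unitary $v\in\cN$ with $\lim_{j\to\cU}\|vy_jv^*-\E_{\sF_j}(vy_jv^*)\|_2=0$.
\end{lem}
\begin{proof}
Let $\sE$ be the sum of three copies $\sK^1,\sK^2,\sK^3$ of $\sK$. We use the abbreviations $\cN_1=\cN(\sK^1)$, $\cN_{12}=\cN(\sK^1\oplus\sK^2)$ and so on. Write $z_j^k$ and $\cI_{kl}$ for the elements and spaces associated with the three inclusions, and identify $\cN$ with $\cN_2$. Let $\cB\subset\cN_2$ be the weakly closed linear span of
$$\{\E_{\sK^2}(aw)\mid a\in\cN_1,\ w\in\cI_{12}\}.$$
It is a left $Q$-module, and it is unchanged if the index $1$ is replaced by $3$.

Take $b=\E_{\sK^2}(aw)$ as above and $b'=\E_{\sK^2}(a'w')$ with $a'\in\cN_3$ and $w'\in\cI_{32}$. For $z\in\cN(\sK^2\oplus\sF')$, taking first the expectation onto $\cN(\sK^2\oplus\sK^3\oplus\sF')$ gives
$$bzb'^*=\E_{\sK^2\oplus\sF'}(awzw'^*a'^*).$$
By (\ref{eq: locality}), $ww'^*\in\cI_{13}\subset\cN_{13}$. The choice $z=1$ thus gives $bb'^*\in Q$. For $z=z_j^2$, the element $awz_j^2w'^*a'^*$ is asymptotic to $az_j^1ww'^*a'^*\in\cN(\sK^1\oplus\sK^3\oplus\sF_j')$. Therefore
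\begin{equation}\label{eq: B}
bb'^*\in Q\quad\text{and}\quad\lim_{j\to\cU}\|bz_jb'^*-\E_{\sF_j'}(bz_jb'^*)\|_2=0.
\end{equation}
By $\|\cdot\|_2$-approximation in one variable at a time, (\ref{eq: B}) holds for all $b,b'\in\cB$.

Suppose that $p\in\cN_2$ is a projection with $\cB p=0$. Then $\cI_{12}p$ is orthogonal to $\cN_1\cN_2$. Let $w\in\cI_{13}$ and $w'\in\cI_{32}$, so that $ww'=\E_{\sK^1\oplus\sK^2}(ww')$ by (\ref{eq: locality}). By the product formula, $\E_{\sK^1\oplus\sK^2}(\cN_{13}\cN_{32})$ involves only words in which all letters from $\sK^1$ precede all letters from $\sK^2$. Hence $ww'$ lies in the $\|\cdot\|_2$-closed span of $\cN_1\cN_2$, and so does $ww'p$. It follows that $\cI_{13}\cI_{32}p=0$. By Lemma~\ref{lem: intertwiners} and symmetry, the right supports of each $\cI_{kl}$ have supremum $1$. Thus $p=0$.

Since $\cB\cB^*\subset Q$, the space $\cB$ contains the polar parts of its elements. Let $v\in\cB$ be a maximal partial isometry, and suppose that it is not unitary. By the previous paragraph there is $b\in\cB$ such that $b_1=b(1-v^*v)\neq0$, and $b_1=b-(bv^*)v\in\cB$. Since $Q$ is a factor and $vv^*\neq1$, there is $c\in Q$ with $(1-vv^*)cb_1\neq0$. The polar part of this element can be added to $v$, which is a contradiction. So $v$ is unitary.

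Now take $b=b'=v$ in (\ref{eq: B}). Approximating $v$ in $\cN(\sK_n)$ and using (\ref{eq: windows}) transfers the conclusion from $z_j$ to $y_j$.
\end{proof}

\subsection{Linearity}

\begin{proof}[Proof of Theorem~\ref{thm: embedding}]
The first assertion is contained in Lemmas~\ref{lem: tight} and~\ref{lem: inequality}. Assume that $|q|=|r|$, and replace $\theta$ by the coarse embedding $\Ad(v)\circ\theta$, with $v$ from Lemma~\ref{lem: unitary}. Along a subsequence, $y_j'=\E_{\sF_j}(y_j)-\E_Q(y_j)$ then satisfies $\|y_j-y_j'\|_2\to0$. Choose an orthonormal basis $(f_l)$ of $\sK$ containing a basis $(f_l)_{l\in I_j}$ of each $\sF_j$. For every vector $e_i$ of the original basis of $\sH$, define self-adjoint elements of $Q$ by
$$a_i=\E_Q(y_i),\qquad u_{li}=\E_Q(s(f_l)y_i).$$

\emph{Step 1: each $y_i$ has degree at most one.}
For $i\neq j$, Proposition~\ref{prop: crossing} with $\sE_0=0$ gives
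$$|\langle y_j'y_i',y_i'y_j'\rangle|\leq\|y_j'y_i'\|_2\,\|y_i'(|r|^Ny_j')\|_2.$$
Let $i\to\infty$, so that $y_i'^2\to1$ weakly, and then let $j\to\infty$. We obtain $\liminf_j\||r|^Ny_j'\|_2\geq|q|=|r|$. As $P_0y_j'=0$ and $\|y_j'\|_2\to1$, this forces
\begin{equation}\label{eq: one letter}
\Big\|y_j-\sum_{l\in I_j}s(f_l)\ot u_{lj}\Big\|_2\to0.
\end{equation}
Let $\Phi(a)$ be the weak limit of $y_jay_j$ along $\cU$, for $a\in\cN$. By (\ref{eq: weak limit}), $\Phi$ is u.c.p.\ and trace preserving, and $\Phi\theta=\theta T_q$. By (\ref{eq: one letter}) and the product formula, $\Phi=T_r\ot\Phi_Q$, where $\Phi_Q(c)=\lim_\cU\sum_{l\in I_j}u_{lj}cu_{lj}$. The equality $\Phi(y_i)=qy_i$ now gives $|q|\|P_my_i\|_2\leq|r|^m\|P_my_i\|_2$. Hence, for all $i$,
$$y_i=a_i+\sum_ls(f_l)\ot u_{li},\qquad\Phi_Q(u_{li})=\epsilon u_{li},\qquad\epsilon=q/r\in\{\pm1\}.$$
Put $h_{ij}=\sum_lu_{li}u_{lj}=\E_Q((y_i-a_i)(y_j-a_j))$. These elements are uniformly bounded.

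\emph{Step 2: $a_i=0$.}
For $z\in\cN$, write the degree two part of $(\id\ot\tau)(z)$ as $\sum_{l,l'}c_{ll'}f_l\ot f_{l'}$, and define the normal functional $\varphi_j(z)=\sum_{l\in I_j}c_{ll}$. Then $\varphi_j\Phi=r^2\varphi_j$. Since $q^4\neq r^2$, the functional $\varphi_j\theta$ vanishes on Wick words of degree four. For $j\neq i$,
$$x_i(x_j^2-1)x_i=W(e_i\ot e_j\ot e_j\ot e_i)+q^2(x_j^2-1),$$
and therefore
\begin{equation}\label{eq: phi}
\varphi_j(y_iy_j^2y_i)-\varphi_j(y_i^2)=q^2\varphi_j(y_j^2).
\end{equation}
Fix $i$ and let $j\to\infty$. Then $\delta_j^2=\sum_{l\in I_j}\|u_{li}\|_2^2\to0$, while $k_j=\sum_{l\in I_j}u_{lj}^2\to1$ weakly by (\ref{eq: one letter}). We have $\varphi_j(y_i^2)=\delta_j^2$ and $\varphi_j(y_j^2)=\tau(k_j)$.

Expand $\varphi_j(y_iy_jy_jy_i)$ by the product formula. Two of the four factors supply the unpaired letters, and the other two are either paired or both supply their constant terms. If the unpaired letters come from the two middle factors, the contribution is $\tau(a_ik_ja_i)+r^2\tau(h_{ii}k_j)$. In each of the finitely many other cases, a factor $y_i$ supplies a letter $f_l$ with $l\in I_j$, and the Cauchy-Schwarz inequality bounds the contribution by $O(\delta_j)$. For example,
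$$\Big|\sum_{l\in I_j}\sum_m\tau(u_{li}u_{mj}u_{lj}u_{mi})\Big|^2\leq\Big(\sum_{l\in I_j}\tau(u_{li}h_{jj}u_{li})\Big)\tau(k_jh_{ii})=O(\delta_j^2).$$
In the limit, (\ref{eq: phi}) becomes $\tau(a_i^2)+r^2\tau(h_{ii})=q^2$. Since $\tau(a_i^2)+\tau(h_{ii})=\tau(y_i^2)=1$ and $r^2=q^2<1$, we conclude that $a_i=0$.

\emph{Step 3: the coefficients commute.}
The element $\Phi_Q(u_{li}^2)-\Phi_Q(u_{li})^2$ is positive and has trace $0$. Thus $u_{li}$ lies in the multiplicative domain of $\Phi_Q$, and $\Phi_Q(h_{ij})=h_{ij}$. On the other hand, $\Phi_Q$ multiplies $h_{ij}-\delta_{ij}=\E_Q(\theta(W(e_i\ot e_j)))$ by $q^2$. Hence $h_{ij}=\delta_{ij}$. For all $i$ and $j$, including $i=j$, we now have
$$2\delta_{ij}+q=\tau(y_iy_jy_iy_j)=2\delta_{ij}+r\sum_{l,m}\tau(u_{li}u_{mj}u_{li}u_{mj}).$$
As $\sum_{l,m}\|u_{li}u_{mj}\|_2^2=1$, it follows that
$$\sum_{l,m}\|u_{li}u_{mj}-\epsilon u_{mj}u_{li}\|_2^2=2-2\epsilon^2=0.$$
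If $\epsilon=-1$, the case $(l,i)=(m,j)$ gives $u_{li}=0$ for all $l$ and $i$, which is impossible. So $q=r$, and the $u_{li}$ generate an abelian algebra $L^\infty(X)$. The relations $h_{ij}=\delta_{ij}$ say that $u_xe_i=\sum_lu_{li}(x)f_l$ defines an isometry for almost every $x$. The asserted formula holds on the generators, and hence on $M$.
\end{proof}

\section{Classification results}

\subsection{Correlations between $q$-Gaussian factors}

\begin{thm}\label{thm: q}
Let $M=\Gamma_q(\sH)$ with $0<|q|<1$ and $\dim\sH=\infty$.
\begin{enumerate}
\item If $r\in(-1,1)$ and $\dim\sK\geq2$, then $M\sim\Gamma_r(\sK)$ if and only if $r=q$ and $\dim\sK=\infty$.
\item Every correlation between $M$ and $M$ is a Bogoliubov bimodule and has index $1$.
\end{enumerate}
\end{thm}
\begin{proof}
If $M\sim\Gamma_r(\sK)$, then Theorem~\ref{thm: embedding} gives $\dim\sK=\infty$ and $|r|\geq|q|>0$. We may therefore exchange the two factors, which gives $|q|=|r|$ and then $q=r$.

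For (2), we may assume that the coefficient algebra is a ${\rm II}_1$ factor, since sub-bimodules of Bogoliubov bimodules are Bogoliubov by Proposition~\ref{prop: bogoliubov}. The correlation is then given by an embedding $a\mapsto(\Gamma(u_x)(a))_x$ as in Theorem~\ref{thm: embedding}. The coarse dimension of this embedding is $\int_X[M:\Gamma_q(u_x\sH)]\,dx$. If $0\neq f\perp u_x\sH$, the vectors $f^{\ot k}$ generate infinitely many orthogonal copies of the standard left $\Gamma_q(u_x\sH)$-module. As the integral is finite, almost every $u_x$ is onto, and the integral equals $1$.
\end{proof}

Correlations with coefficients in $\C$ are the finite index bimodules. So every finite index $M$-bimodule is a finite direct sum of bimodules $\pi_g$, and every automorphism of $M$ is an inner perturbation of a unique $\alpha_g$. Part (2) below uses the comultiplication, in the spirit of \cite{IPV13}.

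\begin{cor}\label{cor: consequences}
The following statements hold.
\begin{enumerate}
\item Every ${\rm II}_1$ factor $L\sim M$ has trivial fundamental group.
\item There is no correlation between $M$ and a (possibly twisted) group von Neumann algebra, or between $M$ and $L^\infty(\mathbb G)$ for a compact quantum group $\mathbb G$ of Kac type.
\item For $q_i,r_j\in(-1,1)$, one has $\Gamma_{q_1}(\sH)\ovt\cdots\ovt\Gamma_{q_m}(\sH)\sim\Gamma_{r_1}(\sH)\ovt\cdots\ovt\Gamma_{r_n}(\sH)$ if and only if $m=n$ and $(r_j)$ is a permutation of $(q_i)$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) An isomorphism $L\cong L^t$ gives a self-correlation of $L$ of index $t^{\pm2}$. Composing it on both sides with a correlation between $M$ and $L$ gives a self-correlation of $M$ with the same index. Hence $t=1$.

(2) Let $B=L_\omega(\Lambda)$ with the embedding $u_g\mapsto u_g\ot\lambda_g$ into $B\ovt L\Lambda$, or let $B=L^\infty(\mathbb G)$ with its comultiplication. In both cases the embedding defines a self-correlation $\cK$ of $B$ that is isomorphic to $L^2B\ot L^2B$ as a $B$-bimodule. Suppose that $\cH$ is a correlation between $M$ and $B$, which we take to be finitely generated as in Section~\ref{sec: vne}. Then $\cH\ot_B\cK\ot_B\overline\cH\cong\cH\ot\overline\cH$ is a self-correlation of $M$ that is coarse as an $M$-bimodule. This contradicts Theorem~\ref{thm: q} and Proposition~\ref{prop: bogoliubov}.

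(3) Drimbe and Vaes \cite{DV25} proved that $q$-Gaussian factors are stably solid. By \cite[Theorem B]{DV25}, if two finite tensor products of nonamenable stably solid factors are von Neumann equivalent, then they have the same length and their tensor factors are von Neumann equivalent after a permutation. Now apply Theorem~\ref{thm: q}.
\end{proof}

\subsection{The equivalence class of $M$}

Let $\sigma$ be a continuous action of a compact group $G$ on a finite factor $C$. Write $L^2(C\rtimes G)$ for the $C$-bimodule $L^2(G;L^2C)$ with $(a\xi b)(g)=\sigma_g(a)\xi(g)b$. We say that $\sigma$ has \emph{finite covolume} if this bimodule is coarse of finite dimension. If $G\subset\cO(\sH)$, we let $G$ act on $M\ovt C$ by $\alpha_g\ot\sigma_g$.

\begin{thm}\label{thm: class}
Let $M=\Gamma_q(\sH)$ with $0<|q|<1$ and $\dim\sH=\infty$. For a ${\rm II}_1$ factor $L$, the following are equivalent.
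\begin{enumerate}
\item $L$ is von Neumann equivalent to $M$.
\item $L$ is stably isomorphic to $(M\ovt C)^G$, for a compact subgroup $G\subset\cO(\sH)$ and an action of $G$ on a finite factor $C$ with finite covolume.
\end{enumerate}
\end{thm}

\begin{ex}\label{ex: twist}
Every action of a finite group on a matrix algebra has finite covolume. So does the dual action of a compact abelian group $G$ on a twisted group factor $C=L_\omega(\widehat G)$, for which $L^2(C\rtimes G)\cong L^2C\ot L^2C$. For instance, let $G=\{\pm1\}^\N$ act diagonally on $\sH$, and let $C$ be the hyperfinite ${\rm II}_1$ factor generated by anticommuting symmetries $\gamma_i$. Then $(M\ovt C)^G$ is generated by the elements $s(e_i)\ot\gamma_i$. They form a mixed Gaussian system with $q_{ii}=q$ and $q_{ij}=-q$ for $i\neq j$. This algebra is thus von Neumann equivalent to $\Gamma_q(\sH)$, and not to $\Gamma_{-q}(\sH)$.
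\end{ex}

We need two lemmas. The first one already proves that (2) implies (1).

\begin{lem}\label{lem: covolume}
Let a compact group $G\subset\cO(\sH)$ act on a finite factor $C$, and put $\cN=M\ovt C$ and $L=\cN^G$. The $L$-$C$ bimodule $L^2\cN$ is coarse of finite dimension if and only if the action has finite covolume.
\end{lem}
\begin{proof}
The $\cN$-bimodule $L^2(\cN\rtimes G)=L^2(G;L^2\cN)$ is a Bogoliubov bimodule over $M$. The constant function $1$ generates a copy of $L^2\cN\ot_LL^2\cN$. By Proposition~\ref{prop: bogoliubov}, this copy is invariant under $L^\infty(G)$, so it is the whole space. As $C$-$\cN$ bimodules, we thus have
$$L^2\cN\ot_LL^2\cN\cong L^2(C\rtimes G)\ot L^2M.$$
The left side is coarse of finite dimension if and only if the $C$-$L$ bimodule $L^2\cN$ is. The right side is if and only if the action has finite covolume.
\end{proof}

\begin{lem}\label{lem: vacuum}
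Suppose that $L\sim M$. After replacing $L$ by an amplification, there are a ${\rm II}_1$ factor $Q$, a coarse embedding $L\subset\cN=M\ovt Q$ of finite coarse dimension, and an $\cN$-bimodule that is Bogoliubov over $M$ and whose vacuum space contains a vector $\zeta$ with
\begin{equation}\label{eq: zeta}
\langle\zeta,a\zeta b\rangle=\tau(\E_L(a)b)\quad\text{for all }a,b\in\cN.
\end{equation}
\end{lem}
\begin{proof}
Start with any coarse embedding $L\subset\cN=M\ovt Q$ of finite coarse dimension. Let $\cL=\langle\cN,e_L\rangle$ be the basic construction, which is a semifinite factor with trace $\Tr$. Then $L^2\cL=L^2\cN\ot_LL^2\cN$ is a self-correlation of $M$ with coefficients in $Q^\op\ovt Q$. By Theorem~\ref{thm: q}, it is a Bogoliubov bimodule $\cV\ot L^2M$. By Proposition~\ref{prop: bogoliubov}, the two actions of $Q$ preserve $\cV$ and commute with $\Pi$. The same proposition, applied to the adjoint map $\overline{L^2\cL}\to L^2\cL$, gives $\cV^*=\cV$.

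We claim that $\cV\cap\cL$ is dense in $\cV$ and that $\cV(\cV\cap\cL)\subset\cV$. The bimodule
$$L^2\cL\ot_\cN L^2\cL=(\cV\ot_Q\cV)\ot L^2M$$
is Bogoliubov. Its projection valued measure is the convolution of the two commuting copies of $\Pi$. It also equals $L^2\cN\ot_LL^2\cN\ot_LL^2\cN$, so $1\ot e_L\ot1$ defines a bimodular contraction $\mathsf m$ from it to $L^2\cL$. This map satisfies $\mathsf m(\xi\ot\eta)=\xi\eta$ for $\xi\in\cN e_L\cN$, and it sends $\cV\ot_Q\cV$ into $\cV$ by Proposition~\ref{prop: bogoliubov}. Let $\eta\in\cV$ be bounded for the left action of $Q$; such vectors are dense in $\cV$. Then $\eta$ is bounded for the left action of $\cN$, so $\xi\mapsto\mathsf m(\xi\ot\eta)$ is bounded on $L^2\cL$. Hence $\eta\in\cL$ and $\cV\eta\subset\cV$. For $b\in\cV\cap\cL$ we get $\eta^*b=(b^*\eta)^*\in\cV$, and the claim follows by density.

Take $0\neq b\in\cV\cap\cL$ and a nonzero spectral projection $f=1_{[\delta,\infty)}(b^*b)$ with $\delta>0$. Then $\Tr(f)<\infty$ and $\cV f\subset\cV$. Replace $L,Q,\cL,\cV$ by their tensor products with $\M_n(\C)$, and $f$ by $f\ot e_{11}$. For large $n$ there are then a partial isometry $w\in\cL$ and a projection $p\in L$ with $ww^*=f$ and $w^*w=pe_L$. Right multiplication by $w$ gives an isomorphism of left $\cN$-modules
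$$L^2M\ot\cV f\cong L^2(\cL)f\to L^2(\cN)pe_L.$$
Thus $\dim_Q\cV f=\tau(p)$, and $\cV f\cong L^2(Q)p'$ for a projection $p'\in Q$ of trace $\tau(p)$. Let $\eta\in\cV f$ correspond to $p'$, and write $\eta w=xe_L$ with $x\in L^2(\cN)p$. Then $\|ax\|_2=\|ap'\|_2$ for all $a\in\cN$. So $x$ is a partial isometry with $xx^*=p'$ and $x^*x=p$. In particular, $\eta\in\cL$ and $xe_Lx^*=\eta\eta^*\in\cV$.

The inclusion $xLx^*\subset M\ovt p'Qp'$, the bimodule $p'L^2(\cL)p'$ and the vector $\zeta=\tau(p)^{-1/2}xe_Lx^*$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: class}]
It remains to prove that (1) implies (2). Take $L\subset M\ovt Q$, the bimodule $\cV\ot L^2M$ and $\zeta\in\cV$ from Lemma~\ref{lem: vacuum}. By (\ref{eq: zeta}), $\zeta$ commutes with $L$. Let $C\subset Q$ be the von Neumann algebra generated by the slices $\E_Q(my)$, where $m\in M$ and $y\in L$. Then $L\subset M\ovt C$. Let $Z$ be the center of $C$. Let $\cD$ be the abelian von Neumann algebra on $\cV$ generated by $\Pi$ and by the left and right actions of $Z$. It acts by $(M\ovt C)$-bimodular maps.

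We first show that $\zeta$ is a trace vector for the algebra $\cC$ generated by $\cD$ and the left action of $C$. For $d\in\cD_+$, the functional $a\mapsto\langle\zeta,da\zeta\rangle$ on $M\ovt C$ is dominated by $\|d\|\tau$, so it has a bounded density $h$. This density commutes with $L$, because $\zeta$ does. It lies in $C$, because $\zeta$ is in the vacuum space. It therefore commutes with all slices of $L$, which means that $h\in Z$. This proves the assertion.

Restrict $\cC$ to $\cW=\overline{\cC\zeta}=L^2\cC$, and let $j_1:C\to\cC$ be the left action. For $y\in L$ we have $\zeta y=y\zeta\in\cW\ot L^2M$, so $\zeta c\in\cW$ for every slice $c$ of $y$. The right action of $C$ commutes with $\cC$, so it preserves $\cW$. It is thus given by right multiplication through an embedding $j_2:C\to\cC$, and $j_2(Z)\subset\cD$. Extend $j_1$ and $j_2$ by the identity of $M$. The measure $\Pi$ takes values in the center of $\cC$, and hence defines an automorphism $\alpha=\int\alpha_g\,d\Pi(g)$ of $M\ovt\cC$. Now (\ref{eq: zeta}) reads
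\begin{equation}\label{eq: joining}
\tau(\alpha(j_1(a))j_2(b))=\tau(\E_L(a)b)\quad\text{for all }a,b\in M\ovt C.
\end{equation}
In particular, $\alpha j_1=j_2$ on $L$. Taking slices shows that $\cC$ is also generated by $\cD$ and $j_2(C)$.

Write $Z=L^\infty(X,\nu)$ and $C=\int^\oplus C_x\,d\nu(x)$. Since $L$ is a factor commuting with $Z$, its inclusion decomposes into embeddings $\iota_x:L\to M\ovt C_x$, and the slices of $\iota_x(L)$ generate the factor $C_x$. On $\cW$ we have $\cD=L^\infty(X\times\cO(\sH)\times X,\mu)$ for a probability measure $\mu$. Taking $a,b\in Z$ in (\ref{eq: joining}) shows that the image of $\mu$ on $X\times X$ is $\nu\times\nu$.

The maps $\E_\cD j_k$ are tracial, so $\E_\cD j_k=j_k\E_Z$ by Dixmier's theorem. Hence $j_1$ and $j_2$ identify $C_x$ and $C_{x'}$, respectively, with the fiber of $\cC$ over $(x,g,x')$. On a $\mu$-conull Borel set we thus obtain a Borel field of isomorphisms $\sigma_{x,g,x'}:C_x\to C_{x'}$ such that
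$$(\alpha_g\ot\sigma_{x,g,x'})\iota_x=\iota_{x'}.$$
By Fubini's theorem and measurable selection, there are $x_0\in X$ and a measurable map $x\mapsto g_x$ such that $(x_0,g_x,x)$ lies in this set for almost every $x$. Put $C_0=C_{x_0}$, $L_0=\iota_{x_0}(L)$ and $\psi_x=\alpha_{g_x}\ot\sigma_{x_0,g_x,x}$. The field $(\psi_x)$ defines a trace preserving isomorphism
$$\psi:M\ovt C_0\ovt Z\to M\ovt C,\qquad\psi(L_0\ot1)=L,\qquad\psi(C_0\ovt Z)=C.$$

Let $G$ be the Polish group of all $(g,\sigma)\in\cO(\sH)\times\Aut(C_0)$ such that $\alpha_g\ot\sigma$ fixes $L_0$ pointwise. The slices of $L_0$ generate $C_0$, so the projection $G\to\cO(\sH)$ is injective. Let $\mu_0$ be the image of $\mu$ under
$$(x,g,x')\mapsto\psi_{x'}^{-1}(\alpha_g\ot\sigma_{x,g,x'})\psi_x\in G.$$
Applying (\ref{eq: joining}) to elements of $\psi(M\ovt C_0\ot1)$ gives
\begin{equation}\label{eq: expectation}
\E_{L_0}=\int_G\alpha_g\ot\sigma\,d\mu_0(g,\sigma).
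\end{equation}
Consequently, $L_0=(M\ovt C_0)^G$.

The restriction of the right side of (\ref{eq: expectation}) to $M$ determines $\int g^{\ot n}\,d\mu_0$ for all $n$. It therefore determines the integrals of all polynomials in the matrix coefficients of $g$, and hence the measure $\mu_0$. Since $(\alpha_g\ot\sigma)\E_{L_0}=\E_{L_0}$ for every $(g,\sigma)\in G$, it follows that $\mu_0$ is left invariant. A Polish group with a left invariant probability measure is compact. Thus $G$ is identified with a compact subgroup of $\cO(\sH)$, which acts continuously on $C_0$.

Finally, $L^2(M\ovt Q)=L^2(M\ovt C)\ot_CL^2Q$, so the $L$-$C$ bimodule $L^2(M\ovt C)$ is coarse of finite dimension. Using $\psi$, we see that the same holds for the $L_0$-$C_0$ bimodule $L^2(M\ovt C_0)$. By Lemma~\ref{lem: covolume}, the action of $G$ on $C_0$ has finite covolume.
\end{proof}

\end{document}
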